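\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\F}{\mathcal F}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Qd}{\operatorname{Qd}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Free actions on products of spheres:\\ a bound in terms of the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

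\begin{document}

\maketitle

\tableofcontents

\section*{Introduction.}

By a theorem of Swan \cite{Sw}, a finite group acts freely on a finite
complex homotopy equivalent to a sphere if and only if it has no
subgroup $(\Z/p)^2$. There is a standard candidate for the general
statement. The {\em rank} $\rk(G)$ of a finite group $G$ is the largest
$r$ such that $G$ contains $(\Z/p)^r$ for some prime $p$. Let $h(G)$ be
the least $k$ such that $G$ acts freely on a finite CW complex homotopy
equivalent to a product of $k$ spheres. The {\em rank conjecture}, which
goes back to Benson and Carlson \cite{BC}, says that $h(G)=\rk(G)$. Our
subject is its existence half, the inequality $h(G)\leq\rk(G)$.

This inequality is known for groups of rank two that do not involve
$\Qd(p)=(\Z/p)^2\rtimes SL_2(\FF_p)$ with $p$ odd (Adem and Smith
\cite{AS}, Jackson \cite{J}), and for $p$-groups of rank three with $p$
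odd (Klaus \cite{Kl}). For an arbitrary group, the best bound known to
us is due to \"Unl\"u and Yal\c{c}\i n \cite{UY}. They show that
$h(G)\leq f+1$ if $G$ has a faithful complex representation in which
every element $g\neq1$ has a fixed space of dimension at most $f$.
However, the rank does not control $f$. The group $\Qd(p)$ has rank two,
and it needs $f\geq p-1$. Thus, as far as we know, the following question
has been open even in rank two.
\begin{itemize}
\item Is $h(G)$ bounded by some function of $\rk(G)$?
\end{itemize}
We answer it affirmatively, with a nearly quadratic function. Namely,
there is an absolute constant $C$ such that the following holds for
every finite group $G$ of rank $r\geq1$ (Theorem~\ref{main} and
Corollary~\ref{exa}).
\begin{enumerate}
\item We have $h(G)\leq Cr^2\log(r+1)$.
\item If $G$ is solvable, then $h(G)\leq Cr\log(r+1)$.
\item If the elements of prime order commute within each Sylow subgroup
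of $G$, then $h(G)\leq r$.
\item For every odd prime $p$, we have $h(\Qd(p))\leq3$.
\end{enumerate}
All the actions we construct are trivial on integral homology. With one
more sphere, each can be replaced by a free {\em smooth} action on a
product of standard spheres.

\medskip

The topological part of the proof has a parallel in Kaledin's description of derived
Mackey functors \cite[\S\S6--7]{K}. There one filters an equivariant
object by support and records its geometric fixed points. The pieces are
glued by a generalized Tate cohomology, which is torsion and vanishes for
groups that are not $p$-groups. This suggests two analogous statements for
equivariant spheres. Firstly, one should be
free to prescribe the fixed points independently at different primes, so
that a single sphere can serve all primes at once. Secondly, it should be
enough to prescribe them rationally, by a character, since passing to
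multiples kills the gluing. We need both statements for spaces rather
than for complexes, so we prove them directly. The result is that $h(G)$
is bounded by the length of a certain sequence of class functions, which
we call a {\em ladder}.

The topological tools have earlier sources. Killing obstructions by
fiberwise joins is due to Connolly and Prassidis \cite{CP}. It was
developed for compatible families of representations in \cite{Kl} and
\cite{UY}, and our Proposition~\ref{step} is a version of their
construction. Representations of different Sylow subgroups were glued
into one sphere by Hambleton and Yal\c{c}\i n \cite{HY}.
Lemma~\ref{linear} is modelled on the use of Stiefel manifolds in
\cite{ADU} and \cite{UY}, and (iii) is close to the constructions of
\cite{Kl} for abelian isotropy groups. The new ingredients are the
counting function of Lemma~\ref{count}, which works in the presence of
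arbitrary fusion, and the proof that every finite group has a short
ladder.

\medskip

Section~\ref{pre} lists the facts we quote. Section~\ref{lad} introduces
ladders. In Section~\ref{glue} we turn a ladder into a free action, and
in Section~\ref{len} we bound its length. Section~\ref{conj} treats
(iii) and (iv).

We do not prove the rank conjecture itself, and we explain in
Remark~\ref{limit} why ladders cannot prove it. Statement (i) uses the
classification of finite simple groups; the other three do not.

\section{Preliminaries.}\label{pre}

\subsection{Equivariant sphere fibrations.}\label{fib}

A {\em family} in a finite group $G$ is a non-empty set $\F$ of subgroups
closed under conjugation and under passing to subgroups. A {\em system of
representations} $V$ on $\F$ is a collection of non-zero complex
representations $V_H$, $H\in\F$, whose characters are the restrictions of
a single conjugation-invariant function on $\bigcup_{H\in\F}H$. We write
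$kV$ for the system $V_H^{\oplus k}$, and $S(V_H)$ for the unit sphere.
For an $H$-space $S$, we denote by $\Aut_H(S)$ the monoid of its
$H$-homotopy self-equivalences.

Let $X$ be a $G$-CW complex with isotropy groups in $\F$. A {\em
$V$-fibration} over $X$ is a $G$-map $Y\to X$ whose homotopy fiber over
every $x\in X^H$ is $H$-homotopy equivalent to $S(V_H)$. Such fibrations
are classified by $G$-maps from $X$ to a $G$-space $B(V)$ with
$$
B(V)^H\simeq B\Aut_H(S(V_H)),\qquad H\in\F;
$$
see \cite{Wn}. (If one regards $G$-spaces as presheaves on the orbit
category, then $B(V)^H$ is the component of $S(V_H)$ in the
$\infty$-groupoid of $H$-spaces, and the classification is descent for
presheaves.) The $t$-fold fiberwise join gives a $G$-map
$\mu_t:B(V)\to B(tV)$.

\subsection{Finite $p$-groups.}

For an integer $r\geq1$, we put
$$
s=4r^2,\qquad \lambda=\lceil\log_2s\rceil.
$$
For a $p$-group $P$, let $\Omega_1(P)$ be the subgroup generated by the
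elements of order $p$.

\begin{lemma}\label{pgr}
Let $P$ be a finite $p$-group of rank at most $r$.
\begin{enumerate}
\item Every subquotient of $P$ is generated by $s$ elements.
\item $P$ has a powerful characteristic subgroup $P_0$ of index at most
$p^{s(\lambda+1)}$, and $\Omega_1(P_0)$ has exponent at most $p^2$.
\item If $P$ has exponent at most $p^m$, then
$|P|\leq p^{s(m+\lambda+1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), it suffices to bound the number of generators of $P$ itself. A
maximal normal abelian subgroup $A\subset P$ is its own centralizer and
has at most $r$ generators. Therefore $P/A$ is a quotient of a closed
pro-$p$ subgroup of $GL_r(\Z_p)$. In the congruence subgroup of level $p$
(level $4$ if $p=2$), every closed subgroup is generated by $r^2$
elements \cite[Theorem 5.2]{DDMS}. A $p$-subgroup of the quotient by this
congruence subgroup has order at most $p^{3r^2/2}$. Hence $P$ needs at
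most $r+r^2+3r^2/2\leq s$ generators.

Given (i), the first claim of (ii) is \cite[Theorem 2.13]{DDMS}, and the
second is \cite[Theorem 1]{FA}. A powerful group with $s$ generators is a
product of $s$ cyclic subgroups \cite[Corollary 2.8]{DDMS}, and this
gives (iii).
\end{proof}

We also use two standard estimates. A group of order $p^n$, $n\geq1$, has
derived length at most $1+\log_2n$. A solvable linear group of degree $s$
over any field has derived length $O(\log s)$ \cite{N}.

\subsection{Simple groups.}\label{simple}

We need the following facts; see \cite{GLS}. Let $L$ be a non-abelian
finite simple group.
\begin{enumerate}
\item[(a)] With finitely many exceptions, $L$ is alternating or of Lie
type. The group $\Out(L)$ is solvable of derived length at most $3$.
\item[(b)] Let $L$ be of Lie type, and let $n$ be the rank of the ambient
simple algebraic group of adjoint type. Then $L$ acts faithfully on the
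Lie algebra of that group, which has dimension at most $4n^2$.
\item[(c)] If $n\geq10$, then $L$ is the quotient by scalars of a group
$\widetilde L$ of type $SL$, $SU$, $Sp$ or $\Omega$. The natural module
of $\widetilde L$ has dimension at most $2n+1$ over a field $\FF_q$
(so $q$ is a square in the unitary case). The group $\widetilde L$
contains $SL_k(q)$ for some $k\geq n/2$. Since $k\geq5$, the group
$SL_k(q)$ is perfect and has trivial Schur multiplier.
\item[(d)] For $L$ of Lie type, the inner, diagonal and field
automorphisms generate a normal subgroup of $\Aut(L)$ of index dividing
$6$. Its elements are induced by semilinear bijections of the modules in
(b) and (c).
\end{enumerate}

\section{Ladders.}\label{lad}

\subsection{Definitions.}

Fix a finite group $G$ and a prime $p$. A {\em $p$-family} is a family
that consists of $p$-subgroups. We denote by $\br{-,-}_H$ the scalar
product of class functions on a subgroup $H$.

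\begin{defn}
A {\em step} on a $p$-family $\F$ is a conjugation-invariant function
$\chi$ on $\bigcup_{H\in\F}H$ such that $\chi(1)>0$, and the restriction
of $\chi$ to every $H\in\F$ is a combination of irreducible characters
with non-negative rational coefficients. We say that $\chi$ {\em leads}
to the $p$-family
$$
\F_\chi=\{H\in\F\mid\br{\chi,1}_H>0\}.
$$
A {\em ladder of length $k$} from $\F$ to $\F'$ is a sequence of $k$
successive steps leading from $\F$ to $\F'$. We denote by $\ell_p(G)$ the
least length of a ladder from the family of all $p$-subgroups to the
family consisting of the trivial subgroup.
\end{defn}

A multiple of $\chi$ is the character of a system of representations, and
$\F_\chi$ consists of the subgroups that fix a non-zero vector. In
particular, $\F_\chi$ is indeed a family. The point of the definition is
that $\chi$ has to be positive only on the subgroups that remain in $\F$.
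As the family shrinks, more steps become available.

\subsection{Counting.}

Our main supply of steps is the following.

\begin{lemma}\label{count}
Let $T\subset G\setminus\{1\}$ be a conjugation-invariant subset that
contains, with every element $t$, all the generators of $\br t$. Let $\F$
be a $p$-family on which the function $H\mapsto|T\cap H|$ takes at most
$k$ non-zero values. Then there is a ladder of length at most $k$ from
$\F$ to $\{H\in\F\mid T\cap H=\emptyset\}$.
\end{lemma}

\begin{proof}
Let $b$ be the largest value, and assume that $b>0$. Put $\chi(1)=b$, put
$\chi=-1$ on $T$, and put $\chi=0$ elsewhere. For $H\in\F$ and an
irreducible character $\psi$ of $H$, the sum of the values of $\psi$ over
$T\cap H$ is Galois-invariant, hence rational. We have
$$
|H|\,\br{\chi,\psi}_H=b\,\psi(1)-\sum_{t\in T\cap H}\overline{\psi(t)}
\geq(b-|T\cap H|)\,\psi(1)\geq0,
$$
and the first inequality is an equality for $\psi=1$. Thus $\chi$ is a
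step, and it leads to the family of those $H\in\F$ with $|T\cap H|<b$.
Now use induction on $k$.
\end{proof}

For a normal subgroup $N\subset G$, let $\F(N)$ be the family of
$p$-subgroups $H$ with $H\cap N=1$. For normal subgroups $M\subset N$,
let $c(M,N)$ be the least length of a ladder from $\F(M)$ to $\F(N)$.
Then $\ell_p(G)=c(1,G)$, and concatenation of ladders gives
\begin{equation}\label{sub}
c(M,N')\leq c(M,N)+c(N,N'),\qquad M\subset N\subset N'.
\end{equation}
Note that for $H\in\F(M)$, the group $H\cap N$ embeds into $N/M$.

\begin{corr}\label{layers}
Assume that the $p$-subgroups of $G$ have rank at most $r$.
\begin{enumerate}
\item If $|H\cap N|\leq p^k$ for all $H\in\F(M)$, then $c(M,N)\leq k$.
\item If the elements of order $p$ commute within each Sylow $p$-subgroup
of $N/M$, then $c(M,N)\leq r$.
\item If $N/M$ is solvable of derived length $d$, then $c(M,N)\leq dr$.
\end{enumerate}
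\end{corr}

\begin{proof}
For (i), take $T=N\setminus\{1\}$ in Lemma~\ref{count}. For (ii), let $T$
be the set of elements of order $p$ in $N$. For $H\in\F(M)$, the set
$(T\cap H)\cup\{1\}$ is an elementary abelian subgroup of $G$. Hence
$|T\cap H|=p^j-1$ with $j\leq r$. For (iii), apply (ii) and \eqref{sub}
to the derived series.
\end{proof}

The bound in (ii) involves the rank of $G$, not the rank of $N/M$, which
can be much larger. This is why we remove normal subgroups starting from
the bottom of a series.

\subsection{Fixed spaces.}

For simple groups of Lie type we need a second kind of step.

\begin{lemma}\label{linear}
Let $M\subset N$ be normal subgroups of $G$. Let $\theta$ be a
$G$-invariant function on the $p$-elements of $N/M$ whose restriction to
every $p$-subgroup $P\subset N/M$ is a combination of irreducible
characters with non-negative rational coefficients. Assume that
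$\br{\theta,1}_P<\theta(1)$ for $P\neq1$, and that $\br{\theta,1}_P$
takes at most $k+1$ values. Then $c(M,N)\leq k$.
\end{lemma}

\begin{proof}
For $H\in\F(M)$, put $d(H)=\br{\theta,1}_{H\cap N}$. Let
$d_0<\dots<d_m=\theta(1)$ be the values of this function, so that
$m\leq k$. The families $\F_i=\{H\in\F(M)\mid d(H)\geq d_i\}$ start with
$\F_0=\F(M)$ and end with $\F_m=\F(N)$. For $i<m$, define $\chi_i$ to be
$\theta-d_i$ on the $p$-elements of $N$ and $0$ outside $N$. On a
subgroup $H\in\F_i$, we have
$$
[H:H\cap N]\,\chi_i=\Ind_{H\cap N}^H(\theta-d_i).
$$
The right-hand side has non-negative rational coefficients, and its
trivial coefficient is $d(H)-d_i$. Thus $\chi_i$ is a step from $\F_i$ to
$\F_{i+1}$.
\end{proof}

\section{From ladders to actions.}\label{glue}

\subsection{Separating the primes.}

We begin with a geometric counterpart of the vanishing of generalized
Tate cohomology away from $p$-groups. Statements of this kind are well
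known in Smith theory (compare \cite{As}). We include the proof.

\begin{prop}\label{base}
Every finite group $G$ acts on a contractible finite-dimensional $G$-CW
complex whose isotropy groups have prime power order.
\end{prop}

\begin{proof}
Let $R$ be $\FF_p$ or $\Z$. Let $W$ be a finite group, and let $Y$ be a
finite-dimensional $W$-CW complex. Assume that $Y^Q$ is $\FF_q$-acyclic
for every non-trivial $q$-subgroup $Q\subset W$, where $q=p$ if
$R=\FF_p$, and $q$ is any prime if $R=\Z$. We claim that attaching free
$W$-cells of bounded dimension makes $Y$ simply connected and
$R$-acyclic.

Indeed, we may first make $Y$ an $(n-1)$-connected complex of dimension
$n\geq2$. Let $P\neq1$ be a Sylow $q$-subgroup of $W$, and let $Y'$ be
the union of the $Y^Q$ for $1\neq Q\subset P$. All intersections of these
subcomplexes are $\FF_q$-acyclic, and hence so is $Y'$. Therefore
$C_*(Y,Y';\FF_q)$ is a complex of free $\FF_q[P]$-modules whose only
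homology is $H_n(Y;\FF_q)$, in the top degree. It follows that this
homology is projective over $\FF_q[P]$. Consequently $H_n(Y;R)$ is
projective over $R[W]$; for $R=\Z$, see \cite[VI.8]{Br}. By the Eilenberg
swindle, we can make it free by attaching free orbits of $n$-cells along
constant maps. A basis is represented by spheres, and attaching free
orbits of $(n+1)$-cells along them proves the claim.

Now start with $X=\emptyset$. Go through the conjugacy classes of
non-trivial subgroups $Q\subset G$ of prime power order, with larger
subgroups first. If $Q$ is a $p$-group, apply the claim to $Y=X^Q$,
$W=N_G(Q)/Q$ and $R=\FF_p$. In other words, attach cells of type $G/Q$ to
make $X^Q$ acyclic over $\FF_p$. This does not change the fixed sets
treated earlier. Finally, apply the claim to $Y=X$, $W=G$ and $R=\Z$.
\end{proof}

\subsection{The gluing groups.}

Next we show that the groups in which the gluing takes place are finite.
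The proof uses the filtration by orbit types.

\begin{lemma}\label{finite}
Let $U$ be a non-zero complex representation of a finite group $H$, let
$k\geq2$, and put $S=S(U^{\oplus k})$. Then $\pi_j\Aut_H(S)$ is finite
for $0\leq j\leq2k-2$. If $t$ is a multiple of its order, then the
$t$-fold join induces the trivial map
$$
\pi_j\Aut_H(S)\to\pi_j\Aut_H(S(U^{\oplus kt})).
$$
\end{lemma}

\begin{proof}
By the equivariant Hopf theorem \cite[II.4]{tD}, an $H$-self-map of a
complex representation sphere is determined up to homotopy by its degrees
on the fixed sets. For an equivalence these degrees are $\pm1$. This
settles finiteness for $j=0$.

Let $j\geq1$. Filter $S$ by orbit types, with larger isotropy groups
first. Restriction of maps gives a finite tower of fibrations with top
term $\Map_H(S,S)$. The fiber corresponding to an isotropy group $K$ is
the space of $W$-maps $S^K\to S^K$ that are the identity on $S^{>K}$.
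Here $W=N_H(K)/K$, and $S^{>K}$ is the set of points whose stabilizer
strictly contains $K$. The action of $W$ on $S^K\setminus S^{>K}$ is
free. By obstruction theory, $\pi_j$ of this fiber has a finite
filtration by subquotients of the finitely generated groups
$$
H^i_W(S^K,S^{>K};\pi_{i+j}(S^K)).
$$
The dimension $n$ of $S^K$ is odd, so these groups are finite unless
$i=n-j$. We have $n\geq2k-1$ and $\dim S^{>K}\leq n-2k$. Therefore
$H^{n-j}(S^K,S^{>K};\Q)=0$ for $1\leq j\leq2k-2$, and the remaining group
is finite as well.

For the last claim, write $f*\dots*f$ as the composition of the $t$ maps
$1*\dots*f*\dots*1$. They are conjugate to each other by permutations of
the factors. These permutations lie in the connected group $U(t)$, which
commutes with $H$. So the $t$ maps represent the same class $\sigma(f)$,
where $\sigma(f)=f*1*\dots*1$. Since $\sigma$ is a homomorphism, the join
sends the class of $f$ to $\sigma(f)^t=\sigma(f^t)=1$.
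\end{proof}

\begin{prop}\label{step}
Let $V$ be a system of representations on a family $\F$, and let $X$ be a
finite-dimensional $G$-CW complex with isotropy groups in $\F$. Then for
some $k$ there is a $kV$-fibration $Y\to X$, with fiber $S^n$ of odd
dimension $n>\max(\dim X,2)$, such that
\begin{enumerate}
\item $Y$ is a finite-dimensional $G$-CW complex whose isotropy groups
$H$ lie in $\F$ and satisfy $V_H^H\neq0$,
\item the fibration is trivial non-equivariantly, and it has a
$G$-invariant orientation,
\item if $G$ acts trivially on $H_*(X;\Z)$, then it acts trivially on
$H_*(Y;\Z)$.
\end{enumerate}
All fiberwise join powers of $Y$ have the same properties.
\end{prop}

\begin{proof}
Attach free cells to $X$ to obtain a $(d-1)$-connected complex $X'$ of
dimension $d>\max(\dim X,1)$. We construct a $G$-map $X'\to B(kV)$ by
induction on skeleta, starting with any $k\geq d$. The fixed sets
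$B(kV)^H$, $H\in\F$, are non-empty and connected, so there is a map on
the $1$-skeleton. Suppose that we have a map on the $j$-skeleton, where
$1\leq j<d$. The obstruction to extending it over a cell
$G/H\times D^{j+1}$ is represented by an element of
$\pi_{j-1}\Aut_H(S(kV_H))$. There are only finitely many subgroups $H$.
By Lemma~\ref{finite}, composition with a suitable $\mu_t$ kills all
these obstructions at once. Replace $k$ by $kt$ and continue.

Since $X'$ is simply connected, the resulting fibration is orientable,
and $G$ acts on its orientations by a sign. One more composition with
$\mu_2$ makes this sign trivial. Let $Y$ be the restriction of the
fibration to $X$. The inclusion $X\to X'$ is null-homotopic, which gives
(ii).

Up to $G$-homotopy equivalence, $Y$ is built by attaching one piece
$G\times_H(D^j\times S(kV_H))$ for each cell $G/H\times D^j$ of $X$. This
gives (i). Since $n>\dim X$, the Gysin sequence gives $G$-isomorphisms
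$H_j(Y)\cong H_j(X)$ for $j<n$, and $H_j(Y)\cong H_{j-n}(X)$ for
$j\geq n$. This gives (iii). The same arguments apply to the join powers.
\end{proof}

\subsection{Realization.}

\begin{theorem}\label{real}
Let $G\neq1$ be a finite group, and assume that $\ell_p(G)\leq k$ for all
primes $p$. Then $G$ acts freely on a finite CW complex homotopy
equivalent to a product of $k$ spheres. It also acts freely and smoothly
on a product of $k+1$ standard spheres. Both actions are trivial on
integral homology.
\end{theorem}

\begin{proof}
For every prime $p$ dividing $|G|$, choose a ladder
$\F_{p,0}\supset\dots\supset\F_{p,k}$ of length exactly $k$, from all
$p$-subgroups to the trivial one. (A shorter ladder can be continued by
steps on the trivial family.) Let $\chi_{p,i}$ be its $i$-th step, and
put $\F_i=\bigcup_p\F_{p,i}$. For each $i$, rescale the functions
$\chi_{p,i}$ so that they restrict to genuine characters, and so that
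$\chi_{p,i}(1)$ does not depend on $p$. Subgroups for different primes
intersect trivially. Hence these functions together define a system of
representations $V_i$ on $\F_{i-1}$. The subgroups that fix a non-zero
vector in it form the family $\F_i$.

Let $X_0$ be the complex of Proposition~\ref{base}. Applying
Proposition~\ref{step} to $V_1,\dots,V_k$ in turn, we obtain
finite-dimensional complexes
$$
X_k\to\dots\to X_1\to X_0,
$$
where $X_i$ has isotropy groups in $\F_i$ and is homotopy equivalent to a
product of $i$ simply connected spheres. The action on $X_k$ is free and
homologically trivial.

To make the complex finite, let $Y_t$ be the $t$-fold fiberwise join of
$X_k$ over $X_{k-1}$. Its chain complex is a bounded complex of free
$\Z[G]$-modules with finitely generated homology, so it is perfect. Let
$S^n$ be the fiber of $X_k\to X_{k-1}$. In the derived category of
$\Z[G]$-modules, the equivariant Euler class gives a map
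$$
\varepsilon:C_*(X_{k-1})\to C_*(X_{k-1})[n+1],
$$
and $C_*(Y_t)$ is the fiber of $\varepsilon^t$. Since $n+1$ is even, the
octahedral axiom gives $[C_*(Y_t)]=t\,[C_*(Y_1)]$ in $K_0(\Z[G])$. The
group $\widetilde K_0(\Z[G])$ is finite \cite{Sw0}. Take $t$ to be its
order. By Wall's theorem \cite{Wa}, $Y_t/G$ is then homotopy equivalent
to a finite complex. This proves the first claim.

The smooth action comes from the standard thickening argument. Let $\Pi$
be the product of $k$ spheres homotopy equivalent to $Y_t$. Embed a
finite simplicial model of $Y_t/G$ into a Euclidean space of large
dimension $D$. Let $N$ be the universal cover of a smooth regular
neighbourhood. Then $N$ is a compact parallelizable manifold with a free
orientation-preserving $G$-action, and $N$ and $\partial N$ are simply
connected. Approximate a homotopy equivalence $\Pi\to N$ by an embedding.
Its normal bundle is stably trivial and of large rank, hence trivial. The
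complement of an open tubular neighbourhood is a simply connected
$h$-cobordism. Therefore $\partial N$ is diffeomorphic to
$\Pi\times S^{D-\dim\Pi-1}$. Up to the middle dimension, the homology of
$\partial N$ agrees with that of $N$. So $G$ acts trivially on it in
these degrees, and by Poincar\'e duality in all degrees.
\end{proof}

\section{The length of a ladder.}\label{len}

Fix a prime $p$ and a finite group $G$ whose $p$-subgroups have rank at
most $r\geq1$. In this section all implied constants are absolute, and we
write $\log r$ for $\log(r+1)$.

A ladder for $G/O_{p'}(G)$ pulls back to a ladder for $G$, and the two
groups have isomorphic Sylow $p$-subgroups. So we assume that
$O_{p'}(G)=1$. Put $R=O_p(G)$. Let $K_1,\dots,K_m$ be the components of
$G$, let $E$ be their product, and let $F=RE$ be the generalized Fitting
subgroup. Recall that the groups $R,K_1,\dots,K_m$ commute with each
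other, and that $C_G(F)\subset F$. We have
$$
F/R\cong E/Z(E)=L_1\times\dots\times L_m,
$$
where $L_i=K_i/Z(K_i)$ is simple, of order divisible by $p$. We estimate
$c(1,R)$, $c(R,F)$ and $c(F,G)$ separately.

\subsection{The normal $p$-subgroup.}

\begin{lemma}\label{low}
We have $c(1,R)=O(r\log r)$.
\end{lemma}

\begin{proof}
Let $R_0\subset R$ be the powerful characteristic subgroup of
Lemma~\ref{pgr}. By that lemma, both $R/R_0$ and $\Omega_1(R_0)$ have
order at most $p^{s(\lambda+3)}$. Hence both have derived length
$O(\log r)$. Every non-trivial subgroup of $R_0$ meets $\Omega_1(R_0)$
non-trivially, so that $\F(\Omega_1(R_0))=\F(R_0)$. Therefore
$$
c(1,R)\leq c(1,\Omega_1(R_0))+c(R_0,R),
$$
and it remains to apply Corollary~\ref{layers}~(iii).
\end{proof}

\subsection{The components.}

Let $a_i$ be the largest rank of the image in $L_i$ of an abelian
$p$-subgroup of $K_i$. Then $a_i\geq1$. The product of such subgroups,
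one in each component, is an abelian subgroup of $G$. It follows that
\begin{equation}\label{sum}
m\leq a_1+\dots+a_m\leq r.
\end{equation}

\begin{lemma}\label{cross}
Assume that $L=L_i$ is of Lie type in characteristic different from $p$,
and put $a=a_i$. Then there are a number $\delta>0$ and an
$\Aut(L)$-invariant function $\theta$ on the $p$-elements of $L$ with the
following property. On every $p$-subgroup $P\subset L$, the function
$\theta$ is a combination of irreducible characters with non-negative
rational coefficients, and
$$
\theta(1)-\br{\theta,1}_P=\delta j
$$
for an integer $j$ with $0\leq j\leq2000a^2$, which is non-zero if
$P\neq1$.
\end{lemma}

\begin{proof}
We use the notation of Subsection~\ref{simple}. If $n\geq10$, let $e$ be
the multiplicative order of $q$ modulo $p$. The group $GL_k(q)$ contains
$\lfloor k/e\rfloor$ commuting copies of $\FF_{q^e}^*$, and hence an
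elementary abelian $p$-subgroup of that rank. Intersecting with $SL_k(q)$
and then projecting to $L$ lowers the rank by at most $2$. The
homomorphism $SL_k(q)\to L$ lifts to the central extension $K_i$, because
$SL_k(q)$ is perfect with trivial Schur multiplier. Thus
$a\geq\lfloor k/e\rfloor-2$, which gives
\begin{equation}\label{rank}
n<2e(a+3).
\end{equation}

We now choose a module $U$ in the defining characteristic.

Suppose first that $n\leq9$, or that $n\geq10$ and $e=1$. By
\eqref{rank}, we have $n\leq9a$. Let $U$ be the Lie algebra, so that
$\dim U\leq324a^2$, and put $\delta_0=1$.

Suppose now that $n\geq10$ and $e>1$. Then $p$ does not divide $q-1$, so
the $p$-subgroups of $L$ lift uniquely to $p$-subgroups of
$\widetilde L$. Let $U$ be the natural module, and put $\delta_0=e$. The
endomorphism field of a non-trivial irreducible $\FF_q$-representation of
a $p$-group contains a primitive $p$-th root of unity. So the dimension
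of such a representation is divisible by $e$. By Maschke's theorem, the
codimension of $U^P$ is then divisible by $e$. By \eqref{rank}, we also
have $\dim U\leq17ae$.

In both cases, the codimension of $U^P$ is $\delta_0j_0$ for an integer
$j_0$ with $0\leq j_0\leq324a^2$, and $j_0\neq0$ for $P\neq1$. Let
$\theta_0$ be the Brauer character of $U$, restricted to the $p$-elements
of $L$. Since $p$ is not the characteristic, $\theta_0$ restricts to an
ordinary character of each $P$, and $\br{\theta_0,1}_P=\dim U^P$. Let$\theta$ be the average of $\theta_0$ over $\Aut(L)$. Then
$\br{\theta,1}_P$ is the average of the numbers $\dim U^{\alpha(P)}$ over
$\alpha\in\Aut(L)$. By (d) of Subsection~\ref{simple}, these numbers are
constant on the cosets of a subgroup of index dividing $6$. Hence we can
take $\delta=\delta_0/6$.
\end{proof}

\begin{lemma}\label{mid}
We have $c(R,F)=O(r^2\log r)$.
\end{lemma}\begin{proof}
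Let $N/R$ be the product of those $L_i$ that are not isomorphic to a
group of Lie type in characteristic different from $p$. The subgroup $N$
is normal in $G$. We claim that the $p$-subgroups of these $L_i$ have
exponent $p^{O(\log r)}$.

This is clear for the finitely many exceptions in (a). The alternating
group $A_n$ has an elementary abelian $p$-subgroup of rank at least
$\lfloor n/p\rfloor-1$. So $n<p(s+2)$ by Lemma~\ref{pgr}~(i), while the
exponent of a $p$-subgroup is at most $n$. Finally, let $L_i$ be of Lie
type in characteristic $p$. If $n\geq10$, the subgroup $SL_k(q)$ gives an
elementary abelian $p$-subgroup of rank $k-1$ in $L_i$. So in all cases
$n\leq2(s+1)$. By (b), the $p$-subgroups of $L_i$ are unipotent linear
groups of degree at most $4n^2$ in characteristic $p$. This proves the
claim.

By Lemma~\ref{pgr}~(iii), we now have $|H\cap N|\leq p^{O(r^2\log r)}$
for every $H\in\F(R)$. Therefore $c(R,N)=O(r^2\log r)$ by
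Corollary~\ref{layers}~(i).

Collect the remaining factors by isomorphism type. This gives a series of
normal subgroups of $G$ from $N$ to $F$ whose quotients have the form
$L^u$. For such a quotient, let $a$ be the least $a_i$ among its $u$
factors, and let $\theta$ be the function of Lemma~\ref{cross}. The
function
$$
(x_1,\dots,x_u)\mapsto\theta(x_1)+\dots+\theta(x_u)
$$
is invariant under $\Aut(L^u)$. It satisfies the assumptions of
Lemma~\ref{linear} with $k=2000ua^2$. Summing over all types and using
\eqref{sum}, we obtain $c(N,F)\leq2000\sum_ia_i^2\leq2000r^2$.
\end{proof}

\subsection{The outer layers.}

\begin{lemma}\label{top}
We have $c(F,G)=O(r^2\log r)$. If $G$ is solvable, then
$c(F,G)=O(r\log r)$.
\end{lemma}

\begin{proof}
Let $\Phi(R)$ be the Frattini subgroup of $R$. We first check that the
natural homomorphism
\begin{equation}\label{emb}
G/F\to GL(R/\Phi(R))\times\Out(L_1\times\dots\times L_m)
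\end{equation}
is injective. Let $K/F$ be its kernel. An element that centralizes
$E/Z(E)$ centralizes the perfect group $E$. Hence $K=E\cdot C_K(E)$. The
group $C_K(E)$ acts trivially on $R/\Phi(R)$, so it acts on $R$ through a
$p$-group. The kernel of this action centralizes $F$, and thus lies in
the $p$-group $Z(F)$. So $C_K(E)$ is a normal $p$-subgroup of $G$. It is
therefore contained in $R$, and $K=F$.

By Lemma~\ref{pgr}~(i), the space $R/\Phi(R)$ has dimension at most $s$.
If $G$ is solvable, then $m=0$, and $G/F$ is a solvable linear group of
degree at most $s$. Its derived length is $O(\log r)$, and
Corollary~\ref{layers}~(iii) applies.

In general, let $N_2$ be the kernel of the permutation action of $G$ on
the factors $L_i$. Let $N_1\subset N_2$ consist of the elements that act
trivially on $R/\Phi(R)$. By \eqref{emb}, the group $N_1/F$ embeds into
$\prod_i\Out(L_i)$, so that $c(F,N_1)\leq3r$. The group $N_2/N_1$ embeds
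into $GL_s(\FF_p)$, whose $p$-subgroups have exponent at most
$p^\lambda$. By Lemma~\ref{pgr}~(iii) and Corollary~\ref{layers}~(i), we
have $c(N_1,N_2)\leq s(2\lambda+1)$. Finally, $G/N_2$ embeds into the
symmetric group on $m\leq r$ letters, whose $p$-subgroups have order at
most $p^r$. Thus $c(N_2,G)\leq r$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Every
finite group $G$ of rank $r\geq1$ acts freely on a finite CW complex
homotopy equivalent to a product of $k$ spheres, where
$$
k\leq Cr^2\log(r+1).
$$
If $G$ is solvable, one can take $k\leq Cr\log(r+1)$. In both cases, $G$
also acts freely and smoothly on a product of $k+1$ standard spheres, and
both actions are trivial on integral homology.
\end{theorem}

\begin{proof}
By \eqref{sub} and Lemmas~\ref{low}, \ref{mid} and \ref{top}, we have
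$\ell_p(G)=O(r^2\log r)$ for every prime $p$. If $G$ is solvable, then
$F=R$, and Lemmas~\ref{low} and \ref{top} give $\ell_p(G)=O(r\log r)$.
Now apply Theorem~\ref{real}.
\end{proof}

\section{Relation to the rank conjecture.}\label{conj}

For particular groups, a single application of Lemma~\ref{count} gives
much more precise information.

\begin{corr}\label{exa}
Let $G\neq1$ be a finite group, and let $k$ be an integer. Assume that
for every prime $p$, a Sylow $p$-subgroup $P\subset G$ satisfies one of
the following conditions:
\begin{enumerate}
\item $|P|\leq p^k$, or
\item $\Omega_1(P)$ is abelian of rank at most $k$.
\end{enumerate}
Then the conclusions of Theorem~\ref{real} hold for $G$ and $k$. In
particular, $h(G)\leq\rk(G)$ whenever all the groups $\Omega_1(P)$ are
abelian, and $h(\Qd(p))\leq3$ for every odd prime $p$.
\end{corr}

\begin{proof}
In either case, Corollary~\ref{layers} with $M=1$ and $N=G$ gives
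$\ell_p(G)\leq k$. The Sylow $p$-subgroup of $\Qd(p)$ has order $p^3$,
and its other Sylow subgroups are cyclic or generalized quaternion.
\end{proof}

\begin{remark}\label{limit}
For odd $p$, we have exactly $\ell_p(\Qd(p))=3$, so that ladders cannot
give the rank conjecture. This is the known obstruction for $\Qd(p)$; see
\cite{J}, and see \cite{OY} for its extension to spherical fibrations. We
recall the argument.

A non-zero representation of $(\Z/p)^2$ always has a non-zero vector
fixed by some subgroup of order $p$. So the first step of a ladder of
length two would have to remove all subgroups $(\Z/p)^2$. Let $V$ be the
corresponding representation of the Sylow subgroup $P$, which is
extraspecial of exponent $p$. Then $V^{Z(P)}$ is a representation of
$P/Z(P)\cong(\Z/p)^2$ in which no subgroup of order $p$ fixes a non-zero
vector. Hence $V^{Z(P)}=0$. But all subgroups of order $p$ in the normal
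subgroup $(\Z/p)^2\subset\Qd(p)$ are conjugate to $Z(P)$. None of them
fixes a non-zero vector of $V$, which forces $V=0$.

We do not know whether $\Qd(p)$ can act freely on a finite complex
homotopy equivalent to a product of two spheres. Nor do we know whether
$\ell_p(G)$ is bounded by a linear function of the rank.
\end{remark}

\end{document}
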